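\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\K}{\mathbb{K}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{A solution of the isometrically homogeneous space problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a real or complex Banach space which is isometric to all of its infinite-dimensional closed subspaces is isometric to $\ell_2$. The result is stable: if all these subspaces are within Banach--Mazur distance $K$ of the space, then its distance to $\ell_2$ is bounded by a function of $K$ that tends to $1$ as $K\to1$ and grows polynomially. The main step is an almost isometric form of the theorem of Komorowski and Tomczak-Jaegermann. We also show that every infinite-dimensional Banach space which is not isometric to a Hilbert space has continuum many pairwise non-isometric infinite-dimensional closed subspaces.
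\end{abstract}

\section{Introduction}

The scalar field $\K$ is $\R$ or $\C$. Banach spaces and their subspaces are infinite-dimensional unless we say otherwise, and subspaces are closed. We write $d(X,Y)$ for the Banach--Mazur distance. Over both fields, a basis is \textit{$K$-unconditional} if all changes of signs $\pm1$ have norm at most $K$. The letter $C$ denotes absolute constants, which may vary from line to line.

\smallskip

A Banach space isomorphic to all of its subspaces is isomorphic to $\ell_2$. This follows from theorems of Gowers \cite{G}, Gowers and Maurey \cite{GM}, and Komorowski and Tomczak-Jaegermann \cite{KT}. The isometric form of the problem asks whether a space isometric to all of its subspaces is isometric to $\ell_2$. It is recorded by Casazza \cite[Section 2]{C} and was raised again by C\'uth, Dole\v{z}al, Doucha and Kurka \cite{CDDK}. The isomorphic theorem does not settle it, because an equivalent norm on $\ell_2$ need not be almost Euclidean on any subspace (Odell and Schlumprecht \cite{OS}). The closest earlier result that we know is due to de Rancourt \cite[Theorem 4.2]{dR}: such a space has a $(1+\varepsilon)$-unconditional basis for every $\varepsilon>0$. We solve the problem, under a weaker hypothesis.

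\begin{thm}\label{thm:main}
If $d(X,Y)=1$ for every subspace $Y$ of a Banach space $X$, then $X$ is isometric to $\ell_2$.
\end{thm}

De Rancourt suggested looking for a quantitative form of the theorem of Komorowski and Tomczak-Jaegermann, and left open whether a strong enough one exists. The next result is such a form.

\begin{thm}\label{thm:quant}
There is a function $\Phi$ with $\lim_{K\to1^+}\Phi(K)=1$ and $\Phi(K)\leqslant CK^{13}$ such that, whenever all subspaces of $X$ have a $K$-unconditional basis,
\[\inf\{d(Y,\ell_2): Y\text{ a subspace of }X\}\leqslant\Phi(K).\]
\end{thm}

Together with the results of \cite{dR,G}, it gives a stable version of Theorem \ref{thm:main}.

\begin{thm}\label{thm:stable}
Suppose that $d(X,Y)\leqslant K$ for every subspace $Y$ of $X$. Then $d(X,\ell_2)\leqslant CK^{40}$. Moreover, for every $\varepsilon>0$ there is $\delta>0$, independent of $X$, such that $K\leqslant1+\delta$ implies $d(X,\ell_2)\leqslant1+\varepsilon$.
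\end{thm}

Godefroy asked how many non-isomorphic subspaces a non-Hilbertian space must have (see \cite{FR}). We answer the isometric counterpart of this question.

\begin{thm}\label{thm:continuum}
A Banach space which is not isometric to a Hilbert space has continuum many subspaces whose mutual Banach--Mazur distances are all greater than $1$.
\end{thm}

The proof of Theorem \ref{thm:quant} keeps the combinatorial frame of \cite{KT}, which builds on work of Johnson--Lindenstrauss--Schechtman, Ketonen and Borzyszkowski. One takes a sum of planes, groups the planes into finite families, and tests unconditionality first inside each family and then along a transversal. The estimates of \cite{KT} lose constant factors, so they detect only large distortion. Two new ingredients let us detect arbitrarily small distortion: an inequality for random almost norming pairs (Lemma \ref{lem:key}), and the fact that certain Euclidean subspaces lying far out in the space combine in a Euclidean way (Proposition \ref{prop:round}).

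\smallskip

Section \ref{sec:lust} contains the finite-dimensional inequalities. The Euclidean subspaces are built in Section \ref{sec:round}. Theorem \ref{thm:quant} is proved in Section \ref{sec:quant}, and the other three theorems in Section \ref{sec:classes}.

\section{Local unconditional structure}\label{sec:lust}

We use a hereditary variant of the constant of Gordon and Lewis \cite{GL}.

\begin{defin}
A \textit{$K$-resolution} of a finite-dimensional normed space $F$ is a sequence $(l_i,u_i)$ in $F^*\times F$ such that, for all $x\in F$ and $x^*\in F^*$,
\[x=\sum_il_i(x)u_i,\qquad \sum_i\big|\re\big(l_i(x)x^*(u_i)\big)\big|\leqslant K\|x\|\|x^*\|.\]
We let $\chi(X)$ be the infimum of those $K$ for which every finite-dimensional subspace of $X$ has a $K$-resolution.
\end{defin}

Given a $K$-resolution, we write
\[[x,x^*]=\sum_i|l_i(x)x^*(u_i)|,\qquad\text{so that}\qquad [x,x^*]\leqslant2K\|x\|\|x^*\|.\]
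Clearly $\chi(Y)\leqslant d(X,Y)\chi(X)$, and $\chi(Y)\leqslant\chi(X)$ if $Y$ is finitely representable in $X$.

\begin{lem}\label{lem:mazur}
If every finite-codimensional subspace of $X$ has a $K$-unconditional basis, then $\chi(X)\leqslant K$.
\end{lem}

\begin{proof}
Let $F\subseteq X$ be finite-dimensional and $\tau>0$. Let $Z$ be the common kernel of finitely many norm-one functionals that $(1+\tau)$-norm $F$. The projection $P\colon F\oplus Z\to F$ has norm at most $1+\tau$. If $(y_i)$ is a $K$-unconditional basis of $F\oplus Z$, then $(y_i^*|_F,Py_i)$ is a $K(1+\tau)$-resolution of $F$.
\end{proof}

\begin{thm}[Komorowski--Tomczak-Jaegermann]\label{thm:KT}
If $X$ has an unconditional basis and $\chi(X)<\infty$, then $X$ has a subspace isomorphic to $\ell_2$.
\end{thm}

Indeed, \cite[Theorem 3.1]{KT} says that a space of finite cotype with an unconditional basis contains either $\ell_2$ or a subspace without local unconditional structure. A $K$-resolution factors the identity of $F$, with constant $2K$, through the sequence space with the unconditional norm $\sup_{\|x^*\|\leqslant1}\sum_i|t_ix^*(u_i)|$. So if $\chi(X)<\infty$, all subspaces of $X$ have local unconditional structure. These factorization constants are unbounded over all finite-dimensional spaces \cite{GL}, so $X$ also has finite cotype \cite{MP}. (The complex case also follows from the real one, applied to the real span of the basis: each finite-dimensional subspace $F$ of that span is uniformly complemented in $F+iF$.)

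\smallskip

In the next two lemmas, $F$ is equipped with a $K$-resolution. Throughout the paper, $\sigma_k$ and $g_k$ are independent random variables. The $\sigma_k$ are uniform on $\{-1,1\}$, and the $g_k$ are standard $\K$-valued Gaussians, with $\E|g_k|^2=1$.

\begin{lem}\label{lem:three}
If $p,q\in F$ and $\alpha,\beta\in F^*$ satisfy $\alpha(p)=\beta(q)=1$, then
\[[q,\alpha]+[p-q,\alpha+\beta]+[p,\beta]\geqslant1.\]
\end{lem}

\begin{proof}
Fix $i$ and put $A=l_i(p)\alpha(u_i)$, $B=l_i(q)\beta(u_i)$, $A'=l_i(q)\alpha(u_i)$ and $B'=l_i(p)\beta(u_i)$. Since $(A+B)^2=(A-B)^2+4A'B'$,
\[|A+B|\leqslant|A-B|+|A'|+|B'|\leqslant|A-B+B'-A'|+2|A'|+2|B'|.\]
Now sum over $i$. The numbers $A+B$ add up to $2$.
\end{proof}

\begin{lem}\label{lem:khin}
For finitely many $x_k\in F$ and $x_k^*\in F^*$,
\[\sum_k[x_k,x_k^*]\leqslant CK\,\E\Big\|\sum_k\sigma_kx_k\Big\|\;\E\Big\|\sum_k\sigma_kx_k^*\Big\|.\]
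\end{lem}

\begin{proof}
Apply the Cauchy--Schwarz and Khintchine inequalities for each $i$. They bound the left-hand side by $C\,\E[\sum\sigma_kx_k,\sum\sigma'_kx_k^*]$, where $\sigma'$ is an independent copy of $\sigma$.
\end{proof}

For a $1$-resolution, $\re(l_i(x)x^*(u_i))\geqslant0$ whenever $x^*$ norms $x$. Rank-one operators with this property are a familiar tool in the study of isometries; see for instance \cite{KR}. The next lemma uses an averaged and approximate form of this positivity.

\begin{lem}\label{lem:key}
There is a nondecreasing function $\omega\colon(0,1]\to(0,\infty)$ with $\lim_{\tau\to0}\omega(\tau)=0$ and the following property. Let $(l_i,u_i)$ be a $(1+\tau)$-resolution of $F$. Given finitely many $p_k,q_k\in F$ and $p_k^*,q_k^*\in F^*$, put
\[x=\sum_k(\sigma_kp_k+g_kq_k),\qquad x^*=\sum_k(\sigma_kp_k^*+\overline{g_k}q_k^*).\]
Suppose that $J=\re\E x^*(x)\leqslant4$ and $M=(\E\|x\|^2\,\E\|x^*\|^2)^{1/2}\leqslant J+\tau$. Then
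\begin{equation}\label{eq:key}
\sum_k\sum_i\Big|l_i(p_k)\overline{q_k^*(u_i)}-l_i(q_k)\overline{p_k^*(u_i)}\Big|\leqslant\omega(\tau).
\end{equation}
\end{lem}

\begin{proof}
Write $s\cdot g=\sum s_kg_k$, $|s|$ for the Euclidean norm, and $r_-=\max(-r,0)$. We claim that for each $\gamma>0$ there is $C_\gamma$ such that, for all $n$, all $\alpha,\beta\in\K$ and all $s,t\in\K^n$,
\begin{equation}\label{eq:compact}
|\alpha t-\beta s|\leqslant\gamma(|\alpha|+|s|)(|\beta|+|t|)+C_\gamma\,\E\Big(\re\big((\alpha+s\cdot g)\overline{(\beta+t\cdot g)}\big)\Big)_-.
\end{equation}
By rotation invariance we may take $n=2$, and by homogeneity $|\alpha|+|s|=|\beta|+|t|=1$. By compactness it is then enough to show that $\alpha t=\beta s$ when the expectation vanishes. In that case the linear forms $A=(\alpha,s)$ and $B=(\beta,t)$ on $\K^3$ satisfy $\re(A\overline B)\geqslant0$ on $\{1\}\times\K^2$, hence on $\K^3$. The pair $(A,B)$ thus omits the value $(1,-1)$. So $A$ and $B$ are proportional, and the claim follows.

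Fix $i$. Put $\alpha_k=l_i(p_k)$, $s_k=l_i(q_k)$, $\beta_k=\overline{p_k^*(u_i)}$ and $t_k=\overline{q_k^*(u_i)}$. Apply \eqref{eq:compact} with $\alpha=\sum\sigma_k\alpha_k$ and $\beta=\sum\sigma_k\beta_k$, and average over the signs. The matrix $(\alpha_kt_j-\beta_ks_j)_{k,j}$ has rank at most $2$, so its trace norm is at most $\sqrt2$ times its Hilbert--Schmidt norm. Khintchine's inequality in Hilbert space therefore gives
\[\sum_k|\alpha_kt_k-\beta_ks_k|\leqslant\sqrt2\Big(\sum_k|\alpha_kt-\beta_ks|^2\Big)^{1/2}\leqslant C\,\E|\alpha t-\beta s|.\]
Also $\alpha+s\cdot g=l_i(x)$ and $\overline{\beta+t\cdot g}=x^*(u_i)$. The $L_1$ and $L_2$ norms of such sums are equivalent, so
\[\E(|\alpha|+|s|)(|\beta|+|t|)\leqslant2\|l_i(x)\|_{L_2}\|x^*(u_i)\|_{L_2}\leqslant C\,\E|l_i(x)|\,\E|x^*(u_i)|.\]
Now sum over $i$. Using an independent copy of $x^*$, we get $\sum_i\E|l_i(x)|\,\E|x^*(u_i)|\leqslant2(1+\tau)M\leqslant20$. Moreover,
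\[2\sum_i\E\big(\re(l_i(x)x^*(u_i))\big)_-\leqslant(1+\tau)M-J\leqslant6\tau.\]
So the sum in \eqref{eq:key} is at most $C\inf_{\gamma>0}(\gamma+C_\gamma\tau)$, which tends to $0$ with $\tau$.
\end{proof}

We shall always apply this lemma in the following setting. The space $F$ lies in a space carrying an auxiliary inner product, linear in the first variable. There are orthonormal vectors $h,y,z$ and a number $\eta>0$ such that
\begin{equation}\label{eq:plane}
p=h+\eta y\in F,\qquad q=z+\eta y\in F,\qquad\langle u,y\rangle=\eta\langle u,h+z\rangle\quad(u\in F).
\end{equation}
For $\nu\in\K^3$, let $Q_\nu$ multiply $h,y,z$ by $\nu_1,\nu_2,\nu_3$ respectively, and put
\[D(\nu)=\sum_i\big|l_i(p)\langle Q_\nu q,u_i\rangle-l_i(q)\langle Q_\nu p,u_i\rangle\big|.\]
This is a seminorm on $\K^3$. Lemma \ref{lem:three}, with $\alpha=\langle\cdot,h\rangle$ and $\beta=\langle\cdot,z\rangle$, reads
\begin{equation}\label{eq:D}
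D(1,0,0)+\eta^{-2}D(0,1,0)+D(0,0,1)\geqslant1.
\end{equation}
Suppose that one of the pairs of vectors in Lemma \ref{lem:key} is a pair $(p',q')$ in $\spn(p,q)$, and that its functionals are $\langle\cdot,Q_\nu p'\rangle$ and $\langle\cdot,Q_\nu q'\rangle$. Its contribution to \eqref{eq:key} is then $|\det(p',q')|\,D(\nu)$, the determinant being taken in the basis $(p,q)$.

\section{Euclidean subspaces}\label{sec:round}

In this section $|\cdot|$ is the usual norm of $\ell_2$, and $X=(\ell_2,\|\cdot\|)$. We assume that $a|x|\leqslant\|x\|\leqslant|x|$ for some $a>0$, and that the canonical basis $(e_n)$ is $1$-unconditional for $\|\cdot\|$. A \textit{block} is a finitely supported vector $v$ with $|v|=1$. A \textit{block sequence} consists of blocks with successive supports.

The first lemma is a variant of Krivine's theorem \cite{Kr}. The operators in its proof are in the spirit of Lemberg's argument \cite{L}.

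\begin{lem}\label{lem:krivine}
There is an ultrafilter $\cV$ on the set of blocks, along which the supports tend to infinity, with the following property. Given $n\in\N$, $\tau>0$ and finitely many Lipschitz functions $f\colon\ell_2\to\R$, there is a block sequence $z_1,\dots,z_n$, supported as far out as we wish, such that each of these functions satisfies
\[\Big|f\Big(\sum_kc_kz_k\Big)-\lim_{v\to\cV}f(|c|v)\Big|\leqslant\tau\qquad(c\in\K^n,\ |c|\leqslant1).\]
\end{lem}

\begin{proof}
Fix a free ultrafilter $\mathcal U$ on $\N$. A \textit{word} is a finitely supported scalar function $\xi$ on a linearly ordered set. If its nonzero values are $\xi(1),\dots,\xi(j)$, in this order, put
\[\hat f(\xi)=\lim_{n_1\to\mathcal U}\cdots\lim_{n_j\to\mathcal U}f\Big(\sum_i\xi(i)e_{n_i}\Big).\]
Listing some zero values as well does not change this limit. Hence, on the words over a given ordered set, $\hat f$ is Lipschitz for the $\ell_2$ norm, with the same constant as $f$. Tensor products of words are ordered lexicographically.

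On $\ell_2([0,1))$, define isometries by $T_m\delta_t=m^{-1/2}\sum_{j=0}^{m-1}\delta_{(j+t)/m}$. Then $T_mT_{m'}=T_{mm'}$, and the word $T_m\xi$ consists of $m$ successive copies of $m^{-1/2}\xi$. For a fixed irrational $t$, the vectors $T_m\delta_t$ are disjointly supported. Let $I_s$ be the set of products of the first $s$ primes with exponents in $\{0,\dots,s-1\}$, and put $\xi_s=(\#I_s)^{-1/2}\sum_{m\in I_s}T_m\delta_t$. Then $|\xi_s|=1$, and $|T_m\xi_s-\xi_s|\to0$ as $s\to\infty$ for each $m$.

Let $\zeta_s$ be the word on $\Z$ given by $\zeta_s(j)=\vartheta_s^j/s$ for $1\leqslant j\leqslant s^2$, where $\vartheta_s=-1$ if $\K=\R$ and $\vartheta_s=e^{2\pi i/s}$ if $\K=\C$. Every unimodular multiple of $\zeta_s$ is within $o(1)$ of a translate of $\zeta_s$. Put $w_s=\xi_s\otimes\zeta_s$. We claim that
\begin{equation}\label{eq:word}
\hat f(c\otimes w_s)-\hat f(|c|w_s)\longrightarrow0\qquad(c\in\K^n).
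\end{equation}
By density, assume that $|c_k|=|c|\sqrt{m_k/m}$ for positive integers $m_k$ with sum $m$. Each of the following steps changes $\hat f$ by $o(1)$. First replace $c_k$ by $|c_k|$, by translating $\zeta_s$ in the $k$-th piece of $c\otimes w_s$. Next replace $\xi_s$ by $T_{m_k}\xi_s$ in that piece. The resulting word has the same list of values as $|c|(T_m\xi_s)\otimes\zeta_s$. Finally replace $T_m\xi_s$ by $\xi_s$. This proves \eqref{eq:word}.

Let $\cV$ consist of the sets $A$ of blocks with $\lim_{s\to\mathcal U}\widehat{1_A}(w_s)=1$. Then $\lim_{v\to\cV}f(rv)=\lim_{s\to\mathcal U}\hat f(rw_s)$. It is enough to obtain the conclusion for $c$ in a finite net. Choose $s$ so that all the relevant numbers $\hat f(c\otimes w_s)$ are close to $\lim_{\cV}f(|c|v)$. Then choose positions $n_1<n_2<\cdots$ that almost realize these finitely many iterated limits. The $z_k$ are the resulting $n$ copies of $w_s$.
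\end{proof}

Applying the lemma with $n=1$ to $f$ and $f(\vartheta\,\cdot)$ shows that $\lim_\cV f(\vartheta v)=\lim_\cV f(v)$ whenever $|\vartheta|=1$. Let $H$ be another copy of $(\ell_2,|\cdot|)$. On $W_j=X\oplus H^j$, put
\[\|(x,h_1,\dots,h_j)\|=\lim_{v_1\to\cV}\cdots\lim_{v_j\to\cV}\big\|x+|h_1|v_1+\dots+|h_j|v_j\big\|.\]
With scalars in place of the $|h_i|$, the right-hand side is a seminorm that depends only on their moduli, and is therefore nondecreasing in these moduli. So the formula defines a norm on $W_j$. It lies between $a|\cdot|$ and $|\cdot|$, where $|\cdot|$ is the norm of the Hilbert sum. It is invariant under changes of signs of the $e_n$, and it is unchanged when an entry $h_i=0$ is deleted.

Let $G\subseteq X$ be finite-dimensional and $n\in\N$, and regard $\K^n$ as a subspace of $H$. Apply Lemma \ref{lem:krivine} to the functions $y\mapsto\|(x+y,h_2,\dots,h_j)\|$, with $(x,|h_2|,\dots,|h_j|)$ in a finite net of the unit ball of $G\oplus\R^{j-1}$. We get block sequences $z_1,\dots,z_n$, arbitrarily far out, for which
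\begin{equation}\label{eq:realize}
\frac{\|(x+\sum c_kz_k,h_2,\dots,h_j)\|}{\|(x,c,h_2,\dots,h_j)\|}\qquad(x\in G,\ c\in\K^n,\ h_i\in H)
\end{equation}
is uniformly as close to $1$ as we wish. In particular $W_j$ is finitely representable in $W_{j-1}$, and so $\chi(W_j)\leqslant\chi(X)$.

We write $x+h$ for $(x,h)\in W_1$. Put $N(x,r)=\|x+h\|$ where $|h|=r$, and $\kappa=N(0,1)\in[a,1]$.

\begin{defin}
Let $\Theta>1$. A finite block sequence with span $L$ is \textit{$\Theta$-round over $G$} if
\[\Theta^{-1}N(x,|\zeta|)\leqslant\|x+\zeta\|\leqslant\Theta N(x,|\zeta|)\qquad(x\in G,\ \zeta\in L\oplus H).\]
The space $X$ is \textit{$\Theta$-round} if such sequences exist over every finite-dimensional $G\subseteq X$, with any prescribed length and arbitrarily far out.
\end{defin}

\begin{prop}\label{prop:round}
The space $X$ is always $3$-round. For every $\Theta>1$ there is $\delta>0$, depending only on $\Theta$, such that $X$ is $\Theta$-round if $\chi(X)\leqslant1+\delta$.
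\end{prop}

The proof rests on an exact statement. Let $\mathcal N$ be the set of norms $\Psi$ on $\R^4$ for which the canonical basis is normalized and $1$-unconditional, and which satisfy
\begin{equation}\label{eq:spread}
\Psi(t,r,s,0)=\Psi(t,r,0,s)=\Psi(t,0,r,s).
\end{equation}
Let $W_\Psi$ be $\K\oplus H^3$ with the norm $\Psi(|t|,|h_1|,|h_2|,|h_3|)$.

\begin{lem}\label{lem:exact}
If $\Psi\in\mathcal N$ and $\chi(W_\Psi)=1$, then $\Psi(t,r,s,0)=\Psi(t,\sqrt{r^2+s^2},0,0)$ for all $t,r,s$.
\end{lem}

\begin{proof}
To each point $(t,r_1,r_2,r_3)\in(0,\infty)^4$ at which $\Psi$ is differentiable and equal to $1$, attach the vector $\nu=(r_j^{-1}\partial_{r_j}\Psi)_{j\leqslant3}$. We first show that these vectors do not span $\R^3$. Suppose that three of them do, and fix $\rho>0$ such that $2\rho^2<r_j^2$ for all $j$ at the three corresponding points.

Take orthonormal sequences $(h_k)_{k\geqslant0}$, $(y_k)_{k\geqslant0}$ and $(z_k)_{k\geqslant0}$ in the three copies of $H$. Let $F$ be spanned by the summand $\K$, by $h_0,y_0,z_0$, and by $p_k=h_k+y_k$ and $q_k=z_k+y_k$ for $1\leqslant k\leqslant n$. Fix a $(1+1/n)$-resolution of $F$. For each $k\geqslant1$, condition \eqref{eq:plane} holds with $\eta=1$; call the associated seminorm $D_k$. For any of our three points, put
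\[x=\sigma_0\Big(t,\sqrt{r_1^2-\rho^2}\,h_0,\sqrt{r_2^2-2\rho^2}\,y_0,\sqrt{r_3^2-\rho^2}\,z_0\Big)+\frac\rho{\sqrt n}\sum_{k=1}^n(\sigma_kp_k+g_kq_k).\]
Let $x^*=\langle\cdot,\Lambda x\rangle$, where $\Lambda$ multiplies the four summands by $t^{-1}\partial_t\Psi,\nu_1,\nu_2,\nu_3$. Euler's identity gives $\E x^*(x)=1$. As $n\to\infty$, the lengths of the four components of $x$ converge in $L_2$ to $(t,r_1,r_2,r_3)$. Those of $\Lambda x$ converge to $\nabla\Psi$, which has dual norm $1$. Hence Lemma \ref{lem:key} gives $\frac1n\sum_kD_k(\nu)\to0$. The $D_k$ are seminorms and our three vectors span $\K^3$, so this holds for every $\nu\in\K^3$. This contradicts \eqref{eq:D}.

So some nonzero $\gamma\in\R^3$ is orthogonal to all the vectors $\nu$. The function $\phi(t,s)=\Psi(t,\sqrt{s_1},\sqrt{s_2},\sqrt{s_3})$ is locally Lipschitz on $(0,\infty)^4$, and its derivative in the direction $(0,\gamma)$ vanishes almost everywhere. By Fubini's theorem and continuity, $\phi$ is constant on every segment of $[0,\infty)^4$ with this direction. Since $\phi(t,s)\geqslant\max_j\sqrt{s_j}$, the vector $\gamma$ has entries of both signs. After multiplying it by a nonzero real number, we can label the three positions so that
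\[\gamma_{j_1}=\alpha>0,\qquad\gamma_{j_2}=-1,\qquad\gamma_{j_3}=\beta\geqslant0,\]
with $j_1\neq2$ if $\beta>0$.

Let $\psi_t(s,s')$ be the value of $\phi(t,\cdot)$ at the point with entries $s,s',0$ in positions $j_1,j_2,j_3$. Adding $s'\gamma$ to this point gives the entries $s+\alpha s',0,\beta s'$. If $\beta>0$, then $j_2$ and $j_3$ lie on the same side of $j_1$, so \eqref{eq:spread} lets us move the last entry to position $j_2$. In both cases we obtain
\[\psi_t(s,s')=\psi_t(s+\alpha s',\beta s').\]
Iterate this identity. The arguments must stay bounded, so $\beta<1$, and in the limit $\psi_t(s,s')=\psi_t(s+\frac\alpha{1-\beta}s',0)$. Taking $t=s=0$ gives $\alpha=1-\beta$. In view of \eqref{eq:spread}, this is the required identity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:round}]
For $\|x\|=1$, define $\Psi(t,r_1,r_2,r_3)=\|(tx,h_1,h_2,h_3)\|$, where $\kappa|h_j|=|r_j|$. Then $\Psi\in\mathcal N$. The space $W_\Psi$ embeds isometrically into $W_3$, so $\chi(W_\Psi)\leqslant\chi(X)$. By \eqref{eq:realize} with $j=2$, it is enough to control the ratio
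\[\Psi(t,r,s,0)\big/\Psi(t,\sqrt{r^2+s^2},0,0).\]
By monotonicity and the triangle inequality it lies in $[1/2,2]$, which gives the first assertion. The set $\mathcal N$ is compact for uniform convergence on the unit sphere of $\R^4$. If $\Psi_n\to\Psi$ and $\chi(W_{\Psi_n})\to1$, then $d(W_{\Psi_n},W_\Psi)\to1$, so $\chi(W_\Psi)=1$. By Lemma \ref{lem:exact}, the ratio therefore tends to $1$ uniformly as $\chi(W_\Psi)\to1$.
\end{proof}

\section{The quantitative theorem}\label{sec:quant}

Let $X$ be $\ell_2$ with an equivalent norm for which the canonical basis is $1$-unconditional. For a block subspace $Y$, let $a(Y)$ and $b(Y)$ be the infimum and the supremum of $\|y\|/|y|$ on $Y\setminus\{0\}$. Put $\Delta=\inf_Yb(Y)/a(Y)$.

\begin{prop}\label{prop:main}
\begin{enumerate}
\item We have $\Delta\leqslant C\chi(X)^6$.
\item As $\chi(X)\to1$, we have $\Delta\to1$, uniformly in $X$.
\end{enumerate}
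\end{prop}

This implies Theorem \ref{thm:quant}. Indeed, a space as in that theorem has $\chi\leqslant K$ by Lemma \ref{lem:mazur}, so it contains a copy of $\ell_2$ by Theorem \ref{thm:KT}. This copy has a normalized $K$-unconditional basis, which is necessarily equivalent to the canonical basis of $\ell_2$. Taking the supremum over all changes of signs gives a $K$-equivalent norm for which the basis is $1$-unconditional and $\chi\leqslant K^2$. The infimum in Theorem \ref{thm:quant} is at most $K\Delta$, where $\Delta$ refers to this new norm.

\smallskip

To prove the proposition, replace $X$ by a block subspace with $b/a\leqslant2\Delta$, keeping the number $\Delta$ unchanged. Rescale the norm so that $b(X)=1$, and put $a=a(X)$. We are now in the setting of Section \ref{sec:round}, with $\Delta\leqslant1/a\leqslant2\Delta$. Every block subspace $Y$ has $b(Y)/a(Y)\geqslant\Delta$, and hence
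\begin{equation}\label{eq:stab}
b(Y)\geqslant\tfrac12,\qquad a(Y)\leqslant2a,\qquad b(Y)-a(Y)\geqslant\tfrac12(1-\Delta^{-1}).
\end{equation}

Both parts use the following construction. Suppose that $X$ is $\Theta$-round. Let $\cA$ be a set of blocks that meets the linear span of every infinite block sequence. Call a block sequence \textit{sparse} if each of its terms is $\Theta$-round over the span of the preceding ones. Infinite sparse sequences exist arbitrarily far out. So we can choose, inductively, disjoint finite index sets $B_1,B_2,\dots$ and a block sequence
\[(y_k)_{k\in B_1},\ (z_k)_{k\in B_1},\ (y_k)_{k\in B_2},\ (z_k)_{k\in B_2},\ \dots\]
such that, for each $t$:
\begin{itemize}
\item the sequence $(y_k)_{k\in B_t}$ is sparse and its span meets $\cA$;
\item the sequence $(z_k)_{k\in B_t}$ is $\Theta$-round over the span of all the earlier vectors.
\end{itemize}
For every $(k_t)\in\prod_tB_t$, the sequence $(z_{k_t})$ is sparse. The spans of $(z_{k_t})_{t\leqslant T}$ and of $(y_{k_t}+z_{k_t})_{t\leqslant T}$ both meet $\cA$ when $T$ is large. By compactness of $\prod_tB_t$, one $T$ works for all choices of $(k_t)$. We discard the sets $B_t$ with $t>T$. A \textit{transversal} is a set with exactly one point in each of $B_1,\dots,B_T$.

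Choose orthonormal vectors $h_*$ and $h_k$, $k\in\bigcup_tB_t$, in $H$. Let $V\subseteq W_1$ be spanned by $h_*$ and all the $h_k,y_k,z_k$. These vectors form a finite basis of $V$ which is orthonormal for $|\cdot|$ and $1$-unconditional for $\|\cdot\|$. In particular, every nonzero vector of $V$ has a norming functional in $V^*$ supported within its own support. Using roundness twice, we also get
\begin{equation}\label{eq:single}
\Theta^{-2}\kappa|v|\leqslant\|v\|\leqslant\Theta^2\kappa|v|\qquad(v\in\spn(h_k,y_k,z_k)).
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:main}(1)]
Take $\Theta=3$ and assume that $K=2\chi(X)$ is finite. Given $\eta_1,\eta_2,\eta_3>0$, let $F$ be spanned by all the vectors $p_k=\eta_1h_k+\eta_2y_k$ and $q_k=\eta_3z_k+\eta_2y_k$. Fix a $K$-resolution of $F$, and put
\[(v_k^1,v_k^2,v_k^3)=(h_k,y_k,z_k),\quad(x_k^1,x_k^2,x_k^3)=(q_k,p_k-q_k,p_k),\quad A_k^j=\big[x_k^j,\eta_j^{-1}\langle\cdot,v_k^j\rangle\big].\]
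Lemma \ref{lem:three} gives $A_k^1+A_k^2+A_k^3\geqslant1$. For scalars $(c_k)$ with $|c|=1$, put $n_j=\eta_j\|\sum c_kv_k^j\|$. Let $\sum d_k\langle\cdot,v_k^j\rangle$ be a norming functional of $\sum c_kv_k^j$. Apply Lemma \ref{lem:khin} to the vectors $c_kx_k^j$ and the functionals $d_k\langle\cdot,v_k^j\rangle$. Since $\eta_j\sum|c_kd_k|\geqslant n_j$, we get
\begin{equation}\label{eq:dominant}
\min_{c_k\neq0}A_k^j\leqslant\frac{CK}{n_j}\sum_{j'\neq j}n_{j'}.
\end{equation}

We run the construction twice, with the parameters in the table below. Both choices of $\cA$ are allowed by \eqref{eq:stab}. Each time we use three kinds of coefficients $c$:
\begin{enumerate}
\item[(i)] $c$ is supported on a single index;
\item[(ii)] $c$ is supported on a set $B_t$, and $\sum c_ky_k\in\cA$;
\item[(iii)] $c$ is supported on a given transversal, with $\sum c_kz_k\in\cA$ in the first run and $\sum c_k(y_k+z_k)/\sqrt2\in\cA$ in the second.
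\end{enumerate}
The last three rows give $(n_1,n_2,n_3)/\kappa$ up to absolute constants.
\[\renewcommand{\arraystretch}{1.2}
\begin{array}{c|c|c}
&\text{first run}&\text{second run}\\\hline
\cA&\{v:\|v\|\geqslant1/3\}&\{v:\|v\|\leqslant3a\}\\
R&\kappa^{-1/3}&(\kappa/a)^{1/3}\\
(\eta_1,\eta_2,\eta_3)&(1,R^{-2},R^{-1})&(R^{-2},1,R^{-1})\\\hline
\text{(i)}&(1,R^{-2},R^{-1})&(R^{-2},1,R^{-1})\\
\text{(ii)}&(1,R,R^{-1})&(R^{-2},R^{-3},R^{-1})\\
\text{(iii)}&(1,\text{at most }R,R^2)&(R^{-2},R^{-3},R^{-4})
\end{array}\]
In each run, a different coordinate dominates by a factor $R\geqslant1$ in each of the three rows. By \eqref{eq:dominant} and (i), one of the three numbers $A_k^j$ is at most $CK/R$ for every $k$. By (ii), each $B_t$ contains an index at which a second one is at most $CK/R$. Apply (iii) to the transversal formed by these indices. At one of them, the third number is at most $CK/R$ as well. Hence $R\leqslant CK$ in both runs, and $\Delta\leqslant\kappa^{-1}(\kappa/a)\leqslant CK^6$.
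\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}(2)]
Fix $\varepsilon\in(0,1/4)$ and suppose that $1-\Delta^{-1}>4\varepsilon$. Choose
\[\mu=\varepsilon^2/64,\qquad\eta\in(0,1/3]\ \text{ with }\ \omega(3\eta)\leqslant\mu^2/4,\qquad\theta=\mu^2\eta^2/3.\]
Let $m\geqslant2/\theta$ be an integer and put $\Theta=(1+\varepsilon/2)^{1/m}$. Assume that $X$ is $\Theta$-round and that $\chi(X)<1+1/m$. By Proposition \ref{prop:round}, it is enough to reach a contradiction when $m$ is large in terms of $\varepsilon$. Below, $o(1)$ denotes a quantity bounded by a function of $\varepsilon$ and $m$ alone that tends to $0$ as $m\to\infty$.

By \eqref{eq:stab}, we can run the construction with $\cA$ the set of blocks $v$ such that $\big|\|v\|-\kappa\big|\geqslant\varepsilon$.

\medskip\noindent\textit{Step 1: norming pairs.}
Let $(v_k)_{k\in B}$ be either $(y_k)_{k\in B_t}$, or $(z_k)_{k\in B}$ for a transversal $B$. We claim that there are $S\subseteq B$ and
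\[w=\sum_{k\in B}c_kv_k+rh_*,\qquad w^*=\Big\langle\cdot,\sum_{k\in B}\lambda_kc_kv_k+\lambda rh_*\Big\rangle\in V^*,\]
such that $|w|=1$, $\|w^*\|=1$, $w^*(w)=\|w\|$, and
\begin{equation}\label{eq:test}
r\geqslant\mu,\qquad|\lambda|\leqslant\frac1\mu,\qquad\max_{k\in S}|c_k|^2\leqslant\frac1m,\qquad\sum_{k\in S}|c_k|^2|\lambda_k-\lambda|\geqslant\mu.
\end{equation}
Take $v=\sum b_kv_k\in\cA$ and let $S=\{k:|b_k|^2\leqslant1/m\}$. Write $v=v'+v''$ with $v''=\sum_Sb_kv_k$, and put $\rho=|v''|$. The function
\[\phi(s)=\|w(s)\|,\qquad\text{where }w(s)=v'+(\cos s)v''+\rho(\sin s)h_*,\]
is $\rho$-Lipschitz, and $\phi(0)=\|v\|$. The vector $v'$ has fewer than $m$ terms. Using sparseness to remove them one at a time, starting from the last, we get $\Theta^{-m}\kappa\leqslant\phi(\pi/2)\leqslant\Theta^m\kappa$. So $|\phi(\pi/2)-\phi(0)|\geqslant\varepsilon/2$, and $\rho\geqslant\varepsilon/\pi$. The values of $\phi$ at $\varepsilon/8$ and $\pi/2-\varepsilon/8$ differ by at least $\varepsilon/4$. Hence there is $s$ between these points at which $\phi$ is differentiable and $|\phi'(s)|\geqslant\varepsilon/8$.

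Let $w=w(s)$, and let $w^*$ be a norming functional supported within the support of $w$. Then $r=\rho\sin s\geqslant\varepsilon^2/(4\pi^2)\geqslant\mu$ and $|\lambda|r=|w^*(h_*)|\leqslant1$. We have $\phi\geqslant\re w^*(w(\cdot))$ with equality at $s$, and $\sum_S|c_k|^2=\rho^2\cos^2s$. Therefore
\[\phi'(s)=\re w^*(w'(s))=-(\tan s)\sum_{k\in S}|c_k|^2\re(\lambda_k-\lambda).\]
Since $\tan s\leqslant8/\varepsilon$, this proves \eqref{eq:test}.

\medskip\noindent\textit{Step 2: randomization.}
Keep this notation. Let $L=\spn(z_k)_{k\in B_t}$ in the first case of Step 1, and $L=\{0\}$ in the second. Let $\zeta$ be a random vector in $V\cap(L\oplus H)$ with $\E|\zeta|^2=r^2$ and $\Var|\zeta|^2=o(1)$. With arbitrary random signs, the same in both sums, put
\begin{equation}\label{eq:random}
x=\sum_{k\in B}\pm c_kv_k+\zeta,\qquad x^*=\Big\langle\cdot,\sum_{k\in B}\pm\lambda_kc_kv_k+\lambda\zeta\Big\rangle.
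\end{equation}
We claim that
\begin{equation}\label{eq:moments}
\E x^*(x)=\|w\|\leqslant1,\qquad\E\|x\|^2\leqslant(1+o(1))\|w\|^2,\qquad\E\|x^*\|^2\leqslant1+o(1).
\end{equation}
The first identity follows from $\E|\zeta|^2=r^2$. Put $\Gamma=\max(1,|\zeta|/r)$. Since $r\geqslant\mu$, we have $\E\Gamma^2=1+o(1)$. Roundness and unconditionality give $\|x\|\leqslant\Theta\Gamma\|w\|$. Next let $u\in\spn(v_k)_{k\in B}$ and $\zeta'\in V\cap(L\oplus H)$, and let $\tilde u$ be $u$ with the signs of \eqref{eq:random} applied. Then
\[|x^*(u+\zeta')|\leqslant\Gamma\big(|w^*(\tilde u)|+|w^*(h_*)||\zeta'|\big)\leqslant\Gamma N(u,|\zeta'|)\leqslant\Theta\Gamma\|u+\zeta'\|.\]
The functional $x^*$ vanishes on the remaining basis vectors of $V$, and coordinate projections are contractive. So $\|x^*\|\leqslant\Theta\Gamma$, which proves \eqref{eq:moments}.

\medskip\noindent\textit{Step 3: the space $F$.}
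For each $t$, apply Step 1 to $(y_k)_{k\in B_t}$. Since $1/m\leqslant\theta/2$, the set $S$ splits into at most $3/\theta$ parts, on each of which $\sum|c_k|^2\leqslant\theta$. So one part $\Omega_t$ satisfies
\begin{equation}\label{eq:omega}
\sum_{k\in\Omega_t}|c_k|^2\leqslant\theta,\qquad\sum_{k\in\Omega_t}|c_k|^2|\lambda_k-\lambda|\geqslant\mu\theta/3.
\end{equation}
Put $\Omega=\bigcup_t\Omega_t$. Let $F$ be spanned by $h_*$, the $y_k$ with $k\notin\Omega$, and the vectors
\[p_k=h_k+\eta y_k,\qquad q_k=z_k+\eta y_k\qquad(k\in\Omega).\]
Since $\chi(W_1)\leqslant\chi(X)$, we can fix a $(1+1/m)$-resolution of $F$. Condition \eqref{eq:plane} holds for each $k\in\Omega$; call the associated seminorm $D_k$. We shall find $k$ for which \eqref{eq:D} fails.

First apply Lemma \ref{lem:key} to $x=\sigma_kp_k+g_kq_k$ and $x^*=\langle\cdot,x\rangle$. Here $J=\E|x|^2\leqslant4$, and $M\leqslant\Theta^4J$ by \eqref{eq:single} and unconditionality. Thus
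\begin{equation}\label{eq:zero}
D_k(1,1,1)=o(1)\qquad(k\in\Omega).
\end{equation}

\medskip\noindent\textit{Step 4: testing inside $B_t$.}
Fix $t$ and use the data chosen for it in Step 3. Define $r_0\geqslant0$ by $r_0^2=r^2-(\eta^{-2}+2)\sum_{\Omega_t}|c_k|^2$. This is possible by the choice of $\theta$. The vector
\[x=\sigma_*\Big(r_0h_*+\sum_{k\in B_t\setminus\Omega_t}c_ky_k\Big)+\sum_{k\in\Omega_t}c_k\big(\sigma_k\eta^{-1}p_k+g_k(q_k-p_k)\big)\]
lies in $F$. It has the form \eqref{eq:random}, with
\[\zeta=\sigma_*r_0h_*+\sum_{k\in\Omega_t}c_k\big((\sigma_k\eta^{-1}-g_k)h_k+g_kz_k\big).\]
We have $\E|\zeta|^2=r^2$ and $\Var|\zeta|^2\leqslant C\eta^{-4}/m$. By \eqref{eq:moments}, Lemma \ref{lem:key} applies to $x$ and the corresponding $x^*$, with $\tau=o(1)$. For $k\in\Omega_t$, the pair $(c_k\eta^{-1}p_k,c_k(q_k-p_k))$ has determinant $c_k^2/\eta$, and its functionals are given by $Q_{(\lambda,\lambda_k,\lambda)}$. Hence
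\[\sum_{k\in\Omega_t}|c_k|^2D_k(\lambda,\lambda_k,\lambda)=o(1).\]
Now $|\lambda_k-\lambda|D_k(0,1,0)\leqslant D_k(\lambda,\lambda_k,\lambda)+|\lambda|D_k(1,1,1)$. So \eqref{eq:test}, \eqref{eq:omega} and \eqref{eq:zero} give an index $k_t\in\Omega_t$ with
\begin{equation}\label{eq:one}
D_{k_t}(0,1,0)=o(1).
\end{equation}

\medskip\noindent\textit{Step 5: testing along a transversal.}
Let $B=\{k_1,\dots,k_T\}$. From now on $c_k,\lambda_k,\lambda,r,S$ and $w$ are the data of Step 1 for $(z_k)_{k\in B}$. Define $r_0\geqslant0$ by $r_0^2=r^2-\mu^2\sum_S|c_k|^2$, and put
\[\zeta=\sigma_*r_0h_*+\mu\sum_{k\in S}g_kc_kh_k.\]
Then $\E|\zeta|^2=r^2$ and $\Var|\zeta|^2\leqslant C/m$. Let $x$ and $x^*$ be given by \eqref{eq:random}, with the signs $\sigma_k$. The vector
\[\tilde x=\sigma_*r_0h_*+\sum_{k\in B}\sigma_kc_kq_k+\mu\sum_{k\in S}g_kc_kp_k\]
lies in $F$. The difference $\tilde x-x$ is a combination of the $y_k$, so $x^*(\tilde x)=x^*(x)$. Also $\E\|\tilde x-x\|^2\leqslant\E|\tilde x-x|^2\leqslant2\eta^2$. By \eqref{eq:moments}, for large $m$ Lemma \ref{lem:key} applies to $\tilde x$ and $x^*$ with $\tau=3\eta$. For $k\in S$, the pair $(c_kq_k,\mu c_kp_k)$ has determinant $-\mu c_k^2$, and its functionals are given by $Q_{(\lambda,0,\lambda_k)}$. Hence
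\[\mu\sum_{k\in S}|c_k|^2D_k(\lambda,0,\lambda_k)\leqslant\omega(3\eta)\leqslant\mu^2/4.\]
For $k\in B$, \eqref{eq:zero} and \eqref{eq:one} give $D_k(1,0,1)=o(1)$, and so
\[|\lambda_k-\lambda|D_k(0,0,1)\leqslant D_k(\lambda,0,\lambda_k)+o(1).\]
By \eqref{eq:test}, some $k\in S$ has $D_k(0,0,1)\leqslant1/4+o(1)$. Then also $D_k(1,0,0)\leqslant1/4+o(1)$, while $\eta^{-2}D_k(0,1,0)=o(1)$. For large $m$ this contradicts \eqref{eq:D}.
\end{proof}

\section{Isometry classes of subspaces}\label{sec:classes}

Following \cite{dR}, call a space \textit{$K$-HI} if any two of its subspaces contain vectors $y$ and $z$, respectively, with $\|y+z\|>K\|y-z\|$. It is \textit{hereditarily indecomposable} if this holds for all $K$. We use two known results, valid for $K'>K\geqslant1$:
\begin{itemize}
\item a $K'$-HI space is not $K$-isomorphic to any of its proper subspaces (de Rancourt \cite[Theorem 4.4]{dR});
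\item every Banach space has a $K$-HI subspace or a subspace with a $K'$-unconditional basis (Gowers \cite{G}, as stated in \cite[Theorem 4.5]{dR}).
\end{itemize}

\begin{proof}[Proof of Theorems \ref{thm:stable} and \ref{thm:main}]
Suppose that $d(X,Y)\leqslant K$ for all subspaces $Y$, and let $K<K_1<K_2<K_3$. Given $Y$, take a $K_1$-isomorphism from $X$ onto a hyperplane of $Y$. Its restriction to $Y$ shows that $Y$ is not $K_2$-HI. So some subspace of $X$ has a $K_3$-unconditional basis. Any two subspaces are at distance at most $K^2$, so all of them have a $K_3^3$-unconditional basis. Theorem \ref{thm:quant} now gives
\[d(X,\ell_2)\leqslant K\,\Phi(K_3^3)\qquad\text{for every }K_3>K.\]
This proves Theorem \ref{thm:stable}. If $K=1$, we get $d(X,\ell_2)=1$. Then $X$ is separable and satisfies the parallelogram law, which proves Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:continuum}]
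Suppose that $X$ has no family of subspaces as in the statement. We show that $X$ is a Hilbert space.

Let $Z\subseteq Y$ be subspaces of $X$, and let $(T_s)_{s\in[0,1]}$ be a norm-continuous path of automorphisms of $Y$ starting at the identity. We claim that
\begin{equation}\label{eq:path}
d(Z,T_1Z)=1.
\end{equation}
Otherwise the continuous function $s\mapsto d(Z,T_sZ)$ takes continuum many values. Two spaces at different distances from $Z$ are at distance greater than $1$ from each other, so this contradicts our assumption.

By Rosendal \cite[Theorem 1]{R}, every Banach space contains either continuum many pairwise non-isomorphic subspaces or a minimal subspace, that is, one that embeds into all of its own subspaces. So $X$ has a minimal subspace. By the two results quoted above, a minimal space contains no hereditarily indecomposable subspace, and indeed Gowers' dichotomy \cite{G} then gives a subspace $Y$ with an unconditional basis.

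Any two subspaces of $Y$ of the same finite codimension are related by a path as above. To see this, split off their intersection and rotate in a finite-dimensional complement of it. By \eqref{eq:path}, every finite-codimensional subspace of $Y$ is therefore at distance $1$ from the closed span of a tail of the basis. Lemma \ref{lem:mazur} gives $\chi(Y)<\infty$, and Theorem \ref{thm:KT} gives a subspace $Y_1$ isomorphic to $\ell_2$.

Let $E\subseteq X$ be two-dimensional. The space $Y_2=E+Y_1$ is isomorphic to $\ell_2$; fix an equivalent Hilbert norm on it. Choose a subspace $Z\supseteq E$ of infinite codimension in $Y_2$. Every subspace of $Z$ is the image of $Z$ under an orthogonal or unitary operator of $Y_2$, and the group of these operators is path-connected in norm \cite{Ku}. By \eqref{eq:path} and Theorem \ref{thm:main}, $Z$ is isometric to $\ell_2$. So every such $E$ is Euclidean, and $X$ satisfies the parallelogram law.
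\end{proof}

\begin{rem}
In Theorem \ref{thm:quant} one has to pass to a subspace, even when $K=1$. A subspace $Y$ of $\K\oplus_\infty\ell_2$ is either contained in $\ell_2$, or spanned by $Y\cap\ell_2$ and a vector $(1,h)$ with $h\perp Y\cap\ell_2$. In both cases it has a $1$-unconditional basis, although $\K\oplus_\infty\ell_2$ is not a Hilbert space.

In Theorem \ref{thm:main}, subspaces of finite codimension do not suffice; see the construction in \cite[Section 3]{C}. The cardinality in Theorem \ref{thm:continuum} is optimal, since a separable space has only continuum many subspaces.

We have not optimized the exponents $13$ and $40$. Because of the compactness arguments in Lemma \ref{lem:key} and Proposition \ref{prop:round}, the proof gives no explicit dependence of $\delta$ on $\varepsilon$. We do not know whether the hypothesis of Theorem \ref{thm:stable} implies $d(X,\ell_2)\leqslant K$.
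\end{rem}

\end{document}
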